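\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cB}{{\cal B}}\newcommand{\cC}{{\cal C}}\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}\newcommand{\cK}{{\cal K}}\newcommand{\cL}{{\cal L}}
\newcommand{\cP}{{\cal P}}\newcommand{\cS}{{\cal S}}\newcommand{\cT}{{\cal T}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{{\rm Hom}}\newcommand{\End}{{\rm End}}
\newcommand{\Tr}{{\rm Tr}}\newcommand{\tr}{{\rm tr}}

\title{Weakly coupled braided systems as orbifolds of Wess-Zumino-Witten models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $\delta>0$ with the following
property. Let a finite braided system with even degenerate part be generated by
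a self-conjugate object whose monodromy with itself is within $\delta$ of the
identity. Then two of M\"uger's crossed products turn it into the product of a
pointed category and a minimal non-degenerate extension of a Wess-Zumino-Witten
category of adjoint type. Nothing is assumed about the dimension of the
generator, the fusion rules or the number of sectors.

As applications, the Moore-Seiberg conjecture in its Witt group form holds at weak
coupling, and the simple unitary modular categories which are neither pointed nor
of Wess-Zumino-Witten type satisfy a universal lower bound on the spread of spins
in the fusion of two non-trivial sectors.
\end{abstract}

\section{Introduction}
The main supply of finite braided systems of endomorphisms comes from the
Wess-Zumino-Witten (WZW) models, that is, from quantum groups at roots of unity,
and from their orbifolds. An orbifold is undone by the crossed product of M\"uger
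\cite{Mu1} and Brugui\`eres \cite{Br}. Sato \cite{Sato} identified this crossed
product with an $\alpha$-induction. He then showed that the quantum double of a
degenerate system with abelian symmetry is a simple current orbifold of
$\hat\Delta\otimes\hat\Delta^{op}$, where $\hat\Delta$ is a minimal
non-degenerate extension. His guiding example was the grading $0$ part of
$SU(N)_k$. It is natural to ask how one can tell, from the braiding alone, that a
system is an orbifold of a WZW model.

Moore and Seiberg \cite{MS} proposed that Chern-Simons theories of compact groups
account for all rational conformal field theories. The quantum double of the
Haagerup subfactor cast doubt on this \cite{HRW}, and the recent census
\cite{Atlas} contains modular data which are not of this form. A weaker statement
is open: every unitary modular category should be Witt equivalent to a
Chern-Simons theory \cite{DMNO, Atlas}.

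The known recognition theorems start from given fusion rules, as in the work of
Kazhdan-Wenzl \cite{KW}, Tuba-Wenzl \cite{TuW} and Creutzig-Gannon-Yang
\cite{CGY}, or from a generator of small dimension \cite{FK, EM}. A theorem which
needs neither is that of Doplicher and Roberts \cite{DR}: when the monodromy is
exactly trivial, the system is a group dual. Drinfeld \cite{Dr} showed that
formal braided deformations of the dual of a semisimple group are quantum groups.
But a finite system has no deformations, and a system with small monodromy need
not be close to the dual of any fixed group. For instance, the monodromy of the
adjoint sector of $SU(N)_k$ is small as soon as $N/k$ is small, however large $N$
may be.

In this paper, we will show that small monodromy alone forces a system to come
from quantum groups. Let $\Delta$ be a finite braided system whose degenerate part
$\Delta^d$ is even. Suppose that it is generated by a self-conjugate object $X$
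with
\[
 \|\varepsilon(X,X)^2-1\|<\delta ,
\]
where $\delta$ is an absolute constant. Put $\cC=\Delta\rtimes\Delta^d$. We will
prove (Theorem \ref{main}) that there is a subcategory $\cE\subset\cC$ of bosonic
simple currents with
\[
 (\cC\cap\cE')\rtimes\cE\ \simeq\ \cP\boxtimes\hat\cL .
\]
Here $\cP$ is pointed, $\cL$ is the grading $0$ part of a WZW category divided by
its degenerate bosons, and $\hat\cL$ is a minimal non-degenerate extension of
$\cL$. One has $\hat\cL=\cL$ unless $\cL$ has a degenerate fermion. Conversely, the
adjoint sector of every WZW model whose level is large compared with its dual
Coxeter number satisfies the hypothesis. It follows that the Witt group
conjecture above holds at weak coupling (Theorem \ref{witt}). For a simple modular
category, it is enough that some two non-trivial sectors braid weakly with each
other (Theorem \ref{simple}). We do not compute $\delta$, and the conjecture remains
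open at strong coupling.

The proof takes place in an ultraproduct. We invert the Knizhnik-Zamolodchikov
construction with bounds independent of all dimensions, and get a symmetric
category. This is an analytic form of the dequantization of \cite{Dr, EK}, and it
rests on the Riemann-Hilbert problem near the trivial representation, which goes
back to Lappo-Danilevsky (see \cite{Hain, Ko}). The symmetric category contains
Lie algebras. The main difficulty is that their dimensions may be infinite, so that
no Tannakian theorem applies. We show that positivity then forces them to be of
classical type. Our computation uses the operator and the three parameters of
Vogel \cite{Vo}, but none of his theorems. To return to the finite systems we use
the BMW and walled Brauer algebras in large rank. In fixed rank we adapt the light
ladders of Elias \cite{El} and the cellular bases of \cite{AST}, so that explicit
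web presentations such as \cite{BER} are not needed.

The plan of the paper is the following. \\
Sec.2 fixes the notation and lists the known results that we use. In Sec.3, we
construct the symmetric category and find the Lie algebras in it. In Sec.4, we
determine those of infinite dimension. In Sec.5, we go back to the finite systems
and prove the main theorem. Sec.6 contains the applications.

\section{Preliminaries}
\subsection{Braided systems and M\"uger's crossed product}
We regard a finite braided system as a strict unitary braided fusion category. We
write $\varepsilon$ for the braiding, $d(Y)$ for the dimension, $\omega_Y$ for the
twist, and often $YZ$ for $Y\otimes Z$. The {\it monodromy} is
$m(Y,Z)=\varepsilon(Z,Y)\varepsilon(Y,Z)$. For simple $Y,Z$, it acts on a simple
summand $U$ of $YZ$ by $\omega_U/\omega_Y\omega_Z$. The operator norm is
$\|a\|$, and $\|a\|_2$ is the Hilbert norm given by the standard trace, so that
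$\|1_Y\|_2^2=d(Y)$.

\begin{defn}
An object $X$ is $\delta$-weakly coupled if $X\cong\bar X$ and
$\|m(X,X)-1\|<\delta$.
\end{defn}

The centralizer of a subcategory $\cK$ is $\cK'$, and $\Delta^d=\Delta\cap\Delta'$.
When $\Delta^d$ is even, that is, when all its twists are $1$, the crossed product
$\Delta\rtimes\Delta^d$ is unitary and modular \cite{Mu1}. We denote by $\cC_{pt}$
the subcategory generated by the invertible objects, and by $\cC_{ad}$ the one
generated by all $Y\bar Y$ with $Y$ simple. In a modular category we have
$\cK''=\cK$ and $\cC_{ad}'=\cC_{pt}$, and each modular subcategory splits off as a
tensor factor \cite{Mu2, DGNO}. A modular category $\hat\cK\supset\cK$ is a
{\it minimal non-degenerate extension} if the centralizer of $\cK$ in it is $\cK^d$.

Let $\cK^\natural$ be the crossed product of $\cK$ by the maximal Tannakian
subcategory of $\cK^d$. A tensor functor is {\it dominant} if each object of its
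target is a summand of an object in its image.

\begin{lem}\label{prelim}
{\rm (1)} If there is a dominant braided functor $\cK_1\to\cK_2$, then
$\cK_1^\natural\simeq\cK_2^\natural$. \\
{\rm (2)} Let $\cC$ be modular and let $\cK\subset\cC$ have a pointed centralizer.
Let $\cE$ be the maximal Tannakian subcategory of $\cK^d$. Then $\cE$ is pointed, and
$(\cC\cap\cE')\rtimes\cE$ is the product of a pointed modular category and a minimal
non-degenerate extension of $\cK^\natural$. \\
{\rm (3)} Let $\cC$ be modular and generated by $X\cong\bar X$. If $Y$ is simple and
$m(Y,U)$ is a scalar for every simple $U\subset X$, then $Y$ is invertible.
\end{lem}

\noindent{\it Proof.}
(1) Write $\cK_1^d={\rm Rep}(G,z)$. The functor $\cK_1\to\cK_2^\natural$ is the free
module functor of a connected \'etale algebra in $\cK_1^d$ \cite[Sec.3]{DMNO}. This
algebra is ${\rm Fun}(G/H)$ with $z\in H$, and the degenerate part of the target
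contains ${\rm Rep}(H,z)$. Hence $H=\langle z\rangle$.

(2) In the modular category $(\cC\cap\cE')\rtimes\cE$, the centralizer of
$\cK^\natural$ is $\cK'\rtimes\cE$ \cite[Prop.4.30]{DGNO}. It is pointed and its
degenerate part is ${\rm Vec}$ or ${\rm sVec}$. So it is $\cP$ or
$\cP\boxtimes{\rm sVec}$ with $\cP$ modular \cite[Cor.A.19]{DGNO}, and we split off $\cP$.

(3) The operator $m(\bar Y,U)$ has the same spectrum as $m(Y,\bar U)$. So
$m(Y\bar Y,U)$ is a scalar, which is $1$ because $\one\subset Y\bar Y$. Thus $Y\bar Y$
is degenerate, and $Y\bar Y=\one$. \hfill$\Box$

\subsection{Quantum groups and skein categories}
{\it Tilting modules.}\
Let $\g$ be a simple Lie algebra whose short roots have squared length $2$. Let $r$
be its lacing number, $h^\vee$ its dual Coxeter number, and $\theta$, $\theta_s$ its
highest root and highest short root. Put $q=e^{\pi i\tau}$. We denote by $\cT_q$
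the ribbon category of tilting modules of $U_q(\g)$ with weights in the root
lattice. We use the following facts \cite{AP, Saw}. The dimension of the Hom space
between two tilting modules is computed from their characters as for $q=1$. Let
$\tau=a/\ell$ in lowest terms, with $\ell$ large. The simple objects of the quotient of
$\cT_q$ by negligible morphisms are the Weyl modules $V_\lambda$ in the alcove
\begin{equation}\label{alcove}
 (\lambda+\rho,\theta)<\ell\quad\text{if } r\mid\ell,\qquad
 (\lambda+\rho,\theta_s)<\ell\quad\text{if } r\nmid\ell,
\end{equation}
and
$\dim V_\lambda=\prod_{\alpha>0}\sin\pi\tau(\lambda+\rho,\alpha)/\sin\pi\tau(\rho,\alpha)$.
For $1/\tau=r(k+h^\vee)$ this quotient is the grading $0$ part $\cC(\g,k)_0$ of the
WZW category $\cC(\g,k)$. Its centralizer in $\cC(\g,k)$ is pointed. A negative level
stands for the reversed braiding.

\medskip\noindent
{\it Skein categories.}\
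Let $N$ be real and put $[x]=\sin\pi\tau x/\sin\pi\tau$. The HOMFLY and Kauffman
categories are the ribbon categories of framed tangles, oriented and unoriented
respectively, modulo the skein relations with parameter $q-q^{-1}$. The generating
object $V$ has twist $q^N$ and dimension $[N]$ in the first case. It has twist $q^{N-1}$
and dimension $[N-1]+1$ in the second. In both cases, $\cH(q,N)$ denotes the full
subcategory on the powers of $A=\bar VV$. For $|N|$ large and $0<|\tau N|$ small, we use
the following facts \cite{We1, We2, TW, BB, Bru, Mo}.

\smallskip
(H1) $\End(A^k)$ has a presentation whose generators are supported on at most two
adjacent factors $A$. Each relation is either supported on three adjacent factors,
or says that two generators with disjoint supports commute.

In the Kauffman case this is the BMW presentation. In the HOMFLY case it is the
presentation of the quantized walled Brauer algebra $\End(\bar V^kV^k)$, transported
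by the isomorphism which moves each $\bar V$ in turn to the far left, over all the
preceding strands.

\smallskip
(H2) For $j<1/|\tau|$, the $j$-th antisymmetrizer and the $j$-th symmetrizer exist in
$\End(V^j)$ as long as their predecessors have non-zero traces. In the HOMFLY case
their traces are $[N]\cdots[N-j+1]/[j]!$ and $[N]\cdots[N+j-1]/[j]!$. In the Kauffman
case they are
\[
 \frac{[N-1]\cdots[N-j+1]}{[j]!}([N-j]+[j]),\qquad
 \frac{[N-1]\cdots[N+j-3]}{[j]!}([N+j-2]+[j]).
\]

(H3) Suppose that $N>0$ and $N,1/\tau\in\mathbb Z$, or, in the Kauffman case, that
$N<0$ and $N,1/\tau\in2\mathbb Z$. Then the quotient of $\cH(q,N)$ by negligible
morphisms, completed under sums and summands, is a fusion category with a dominant
braided functor to some $\cC(\g,k)_0$, where $\g=\mathfrak{sl}_N$, $\mathfrak{so}_N$ or
$\mathfrak{sp}_{|N|}$. This functor is an equivalence except for $\mathfrak{so}_N$ with
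$N$ even, where it is the restriction from $O(N)$ to $SO(N)$.

\subsection{Ultraproducts}\label{ultra}
Until the proof of Theorem \ref{main}, we fix unitary modular categories $\cC_p$
($p\in\mathbb N$) with self-conjugate generators $X_p$ such that
$\|m(X_p,X_p)-1\|\to0$. We also fix a free ultrafilter, to which the words ``almost
all $p$'' refer. Let $K$ be the ultrapower of $\mathbb C$, and let $(\cC,X)$ be the
ultraproduct of the $(\cC_p,X_p)$. Objects, morphisms and scalars are sequences, identified when
they agree for almost all $p$. Norms, sums over simple summands, spectral
projections and convergent power series are taken termwise.

A scalar is {\it finite} if it is bounded by an ordinary real number, and
{\it infinitesimal} if its absolute value is smaller than all positive ordinary real
numbers. We write $O(1)$ and $o(1)$ for such scalars, $a\approx b$ for $a-b=o(1)$, and
$a\sim b$ for $a=(1+o(1))b$. If all members of a termwise finite family are
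infinitesimal, then so is their maximum. Our estimates are therefore automatically
uniform in the simple summands of an object.

Let $\cB\subset\cC$ consist of the summands of finite sums of powers $X^k$ with
$k\in\mathbb N$. Every monodromy in $\cB$ is infinitesimally close to $1$. We put
\[
 t_{Y,Z}=\log m(Y,Z),
\]
which is natural, skew-adjoint and of infinitesimal norm. By modularity, a simple
object $Z\in\cB$ with $t_{Z,X}=0$ is $\one$.

\section{The symmetric category behind a weakly coupled braiding}
\subsection{Dequantization}
Let $\tau_{ij}=\tau_{ji}$ ($1\le i\ne j\le k$) be small elements of a Banach algebra.
The connection $\nabla=d-\frac1{2\pi i}\sum_{i<j}\tau_{ij}\,d\log(z_i-z_j)$ is flat
exactly when
\begin{equation}\label{ibr}
 [\tau_{ij},\tau_{il}+\tau_{jl}]=0,\qquad[\tau_{ij},\tau_{lm}]=0
\end{equation}
for distinct indices. Its monodromy is then a representation $Z_\tau$ of the groupoid
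of parenthesized braids \cite{Dr}. The half twist of adjacent blocks $I,J$ goes to
$e^{\tau_{IJ}/2}$, where $\tau_{IJ}=\sum_{i\in I,j\in J}\tau_{ij}$. The change of
brackets on adjacent blocks $I,J,L$ goes to $\Phi(\tau_{IJ},\tau_{JL})$. Drinfeld's
associator $\Phi$ is a non-commutative power series with a positive radius of
convergence, and it is $1$ on commuting arguments.

An {\it infinitesimal braiding} on a symmetric category is a natural family
$t_{Y,Z}\in\End(YZ)$ which commutes with the symmetry $s$ and satisfies
$t_{YZ,U}=t_{Y,U}+t_{Z,U}$. Its {\it quantization} is the braided category obtained by
multiplying the symmetry by $e^{t/2}$ and the associator by $\Phi(t_{12},t_{23})$.

\begin{lem}\label{RH}
Let $\rho$ be a representation of the pure braid group on $k$ strands in a Banach
algebra. If the standard generators are sufficiently close to $1$, with a bound
depending only on $k$, then $\rho=Z_\tau$ for a unique small solution $\tau$ of
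{\rm(\ref{ibr})}.
\end{lem}

\noindent{\it Proof.}
Choose smooth based loops $\gamma_{ij}$ in the configuration space which represent
the generators. For arbitrary small $\tau$, the holonomy of $\nabla$ along
$\gamma_{ij}$ is a convergent series $1+\tau_{ij}+\cdots$. By the inverse function
theorem, we can choose $\tau$ so that these holonomies are the $\rho(\gamma_{ij})$.

The curvature is $\sum_\nu r_\nu\eta_\nu$. Here the $r_\nu$ are the values of a basis
of the relators (\ref{ibr}), and the $\eta_\nu$ are closed $2$-forms which are
independent in cohomology, by Arnold's theorem. The configuration space is
aspherical. So, by Hopf's formula, its second homology is spanned by finitely many
discs $D$ whose boundaries are relations among the $\gamma_{ij}$. The holonomy around
$\partial D$ is $1$. By the non-abelian Stokes formula it also equals
\[
 1\pm\sum_\nu r_\nu\int_D\eta_\nu+O(\max\|\tau_{ij}\|\cdot\max\|r_\nu\|),
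\]
with a constant independent of the algebra. Hence all $r_\nu$ vanish when $\tau$ is
small. Now $\rho$ is conjugate to $Z_\tau$ by an element close to $1$, and we conjugate
$\tau$ by this element. Uniqueness follows from
$Z_\tau(\gamma_{ij})=1+\tau_{ij}+\cdots$. \hfill$\Box$

\begin{prop}\label{deq}
There is a symmetric monoidal category $\cS$ with the same objects, morphisms and
tensor product as $\cB$, such that $t$ is an infinitesimal braiding on $\cS$ and $\cB$ is
its quantization. The symmetry is the unitary $s=\varepsilon e^{-t/2}$. The associator
$\Psi$ and its inverse are convergent series in $t\otimes1$ and $1\otimes t$ with
constant term $1$, and each of their other monomials contains both variables.
\end{prop}

\noindent{\it Proof.}
Fix objects $Y_1,\dots,Y_k$ with $k\le4$. A bracketed ordering $\pi$ gives a product
$Y_\pi$, and a parenthesized braid $\gamma:\pi\to\pi'$ gives a unitary
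$\rho(\gamma):Y_\pi\to Y_{\pi'}$. Lemma \ref{RH} provides
$\tau^\pi_{ij}\in\End(Y_\pi)$. The morphism
$u_{\pi'\pi}=\rho(\gamma)Z_{\tau^\pi}(\gamma)^{-1}$ does not depend on $\gamma$. By
uniqueness it conjugates $\tau^\pi$ to $\tau^{\pi'}$, so that
$u_{\pi''\pi'}u_{\pi'\pi}=u_{\pi''\pi}$.

For $k=2$ we get $\tau_{12}=t$ and $u=s$. For $k=3$ we define $\Psi$ as the $u$ of the
change of brackets. In general, apply the uniqueness in Lemma \ref{RH} to the braids
which move two or three adjacent blocks as cables. It shows that $\tau_{IJ}$ is
$t_{Y_I,Y_J}$, and that the $u$ of an elementary move on blocks is the corresponding
$s$ or $\Psi$, all tensored with identities. The first fact is the additivity of $t$.
The second, together with the composition law for $u$, gives the pentagon and
hexagon identities and $s^2=1$.

By construction, $\Psi^{-1}=\Phi(t\otimes1,\Psi^{-1}(1\otimes t)\Psi)$. So $\cB$ is the
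quantization of $\cS$. Solving this equation by iteration gives the series for
$\Psi^{\pm1}$, which reduce to $1$ when either variable vanishes. In particular $\Psi$ is
natural and satisfies the unit axiom. \hfill$\Box$

\medskip
Suppose that one of $t\otimes1$, $1\otimes t$ acts as a scalar on a morphism $u$, and
let $b$ be the other one. Looking at the rightmost $b$ in each monomial, we get
\begin{equation}\label{est}
 \|(\Psi^{\pm1}-1)u\|\le o(1)\|bu\|,
\end{equation}
and the same holds for $\Psi^*$.

\subsection{Lie algebras in $\cS$}
We do not know yet that any non-trivial object has a dual in $\cS$. Indeed, dimensions
may be infinite, and then an infinitesimal change of the associator could destroy
the conjugate equations. So we first argue without duals. We compute in $\cS$ and
suppress its associators and symmetries.

For simple $Y$, fix an isometry $v_Y:\one\to\bar YY$. For simple $Y,Z$, put
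\[
 \xi_{Y,Z}=t_{Y,Z}(v_Y\otimes v_Z)\in\Hom(\one,\bar YY\otimes\bar ZZ),\qquad
 |t_{Y,Z}|=\frac{\|t_{Y,Z}\|_2}{\sqrt{d(Y)d(Z)}} .
\]

\begin{lem}\label{xi}
We have $(v_Y\otimes v_Z)^*t_{Y,Z}^2(v_Y\otimes v_Z)\sim-|t_{Y,Z}|^2$. If
$\xi_{Y,Z}=\lambda\,v_Y\otimes v_Z$, then $t_{Y,Z}=\lambda$.
\end{lem}

\noindent{\it Proof.}
Order the strands as $(\bar YY)(Z\bar Z)$, and call the resulting unit vector $u$. In
$\cB$ we have $\|(1\otimes t\otimes1)u\|=|t|$. Two associators lead to
$(\bar Y(YZ))\bar Z$. The first fixes $u$, by naturality. The second moves it by
$o(1)|t|$, by (\ref{est}). The same holds for $u^*$, and the first claim follows. In the
situation of the second claim, $u$ is an eigenvector of both arguments of $\Phi$, so
the second associator fixes it too. Then $(1\otimes(t-\lambda)\otimes1)u=0$ in $\cB$.
\hfill$\Box$

\begin{defn}
A simple object $W$ occurs in $\xi_{Y,Z}$ if $\xi_{Y,Z}$ has a non-zero component in
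the $W$-isotypic part of $\bar YY$. A {\rm gluon} is a simple object $W\not\cong\one$
which occurs in some $\xi_{Y,Z}$.
\end{defn}

\begin{prop}\label{gluon}
Let $W$ be a gluon occurring in $\xi_{Y,Z}$. \\
{\rm (1)} We have $t_{W,Z}\neq0$, and $t_{W,W'}=0$ for every gluon $W'\not\cong W$. \\
{\rm (2)} $W$ is a Lie algebra in $\cS$, self-dual by an invariant symmetric form. Its
dimension $n$ in $\cS$ satisfies $n\sim d(W)$. Let $x_a$ denote its action on its tensor
powers. There $t=\chi\sum_a x_a\otimes x_a$, where $\chi\neq0$ is imaginary and
infinitesimal and $-\sum_ax_a^2=1$ on $W$. Moreover $|t_{W,W}|^2\sim|\chi|^2/d(W)$. \\
{\rm (3)} If $W$ acts trivially on a simple summand of $W^k$, this summand is $\one$.
\end{prop}

\noindent{\it Proof.}
(1) Let $U$ be simple. Since $(t_{\bar Y,U}+t_{Y,U})v_Y=0$, the vector
$\eta=[t_{Y,U},t_{Y,Z}](v_Y\otimes v_Z\otimes v_U)$ has two expressions,
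\begin{equation}\label{eta}
 \eta=t_{\bar YY,U}(\xi_{Y,Z}\otimes v_U)=-t_{\bar YY,Z}(\xi_{Y,U}\otimes v_Z).
\end{equation}
Project $\bar YY$ onto its $W$-isotypic part. By naturality, the first expression
becomes the image of $\xi_{W,U}$ under a non-zero element of
$\Hom(W,\bar YY)\otimes\Hom(\bar W,\bar ZZ)$, and such an element acts injectively. The second
expression is $\bar W$-isotypic in $\bar UU$, and it vanishes if $t_{W,Z}=0$. So only
$W$ can occur in $\xi_{W,U}$. By modularity and Lemma \ref{xi}, there is a $U$ with
$\xi_{W,U}\ne0$. Hence $t_{W,Z}\neq0$.

The object $\bar W$ occurs in $\xi_{Z,Y}$, so only $\bar W$ can occur in
$\xi_{\bar W,U}$. But, up to a phase, $\xi_{\bar W,U}$ is $\xi_{W,U}$ with its first two
strands exchanged. Hence $W\cong\bar W$. Since $W$ occurs in $\xi_{U,W}$ for our
$U$, we also get $\xi_{W,W}\ne0$. If $\xi_{W,W'}\neq0$, the object occurring in it is both
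$W$ and $W'$. This proves (1).

(2), (3) Put $v=v_W$, $M_U=\Hom(W,\bar UU)$ and $I=\Hom(\one,W^3)\cong M_W$. Take
$Y=Z=W$ in (\ref{eta}). Then $\eta\in M_W\otimes M_W\otimes M_U\otimes I$. The first
expression is the product of $\xi_{W,W}$ in the factors $1,2$ and $\xi_{W,U}$ in the
factors $4,3$. The second is the product of $\xi_{W,U}$ in the factors $1,3$ and
$\xi_{W,W}$ in the factors $4,2$, up to a sign and a fixed permutation acting on $I$. A
non-zero tensor which splits in both ways is a product of four vectors. Therefore
$\xi_{W,U}=(1\otimes1\otimes\iota_U)f$, with $\iota_U\in M_U$ and with $f\in I$ independent of $U$.

Take also $U=W$. By (\ref{ibr}), $\eta$ is alternating in its three pairs of strands. So its three
vectors in $M_W$ are proportional and $f$ is alternating. After rescaling, we have
$\xi_{W,W}=(\iota\otimes\iota)v$ and $f=(\iota\otimes1)v$, where $\iota=\iota_W$. Since
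$\xi_{W,W}$ is symmetric in its two pairs, $sv=v$. Thus $f=(1\otimes\iota)v$ as well, and
$t_{W,U}(1_W\otimes v_U)=(1\otimes\iota_U)\iota$. By additivity,
\begin{equation}\label{coact}
 t_{W^k,U}(1\otimes v_U)=(1\otimes\iota_U)\partial,
\end{equation}
where $\partial:W^k\to W^kW$ is the sum of $\iota$ applied to each factor. Since
$t_{\one,W}=0$, we get $\partial f=0$. Write $\xi_{ij|kl}=t_{jl}v_{ij}v_{kl}$ for
$\xi_{W,W}$ placed on the indicated strands. Then $\partial f=0$ is the Jacobi identity
\[
 \xi_{12|34}+\xi_{23|14}+\xi_{31|24}=0 .
\]

Let $\chi$ be the eigenvalue of $t_{W,W}$ on $v$. Evaluating $t_{12}+t_{13}$ on $f$, we
see that its eigenvalue on $\iota$ is $\chi/2$. Apply $v_{12}^*v_{34}^*t_{24}$ to the
Jacobi identity. The first term is given by Lemma \ref{xi}. Since
$\xi_{31|24}=-t_{12}v_{31}v_{24}$, the third term gives $-\chi^2\kappa/2$, where
$\kappa=v_{12}^*v_{34}^*v_{31}v_{24}$. The second term gives the same, by antisymmetry
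in the strands $1,2$. Hence
\[
 \chi^2\kappa\sim-|t_{W,W}|^2\neq0 .
\]
Now $\kappa1_W=(v^*\otimes1)\Psi^{-1}(1\otimes v)$. So $W$ is self-dual in $\cS$, with
dimension $n=1/\kappa$. Bending one strand of $\iota$ gives a Lie bracket, and bending
$\partial$ gives its action. The formula $\xi_{W,W}=(\iota\otimes\iota)v$ says that $t$ is
a multiple of $\sum x_a\otimes x_a$, and we rescale the bracket as in the statement.
Assertion (3) follows from (\ref{coact}), Lemma \ref{xi} and modularity.

It remains to compare $\kappa$ with the value $\pm1/d(W)$ of $(v^*\otimes1)(1\otimes v)$ in
$\cB$. In a non-constant monomial of $\Psi^{-1}$, the leading factors $t\otimes1$ and the
trailing factors $1\otimes t$ act by $\chi$. What is left is either empty, or begins with
$1\otimes t$ and ends with $t\otimes1$. Hence
$|\kappa\mp1/d(W)|\le o(1)/d(W)+O(1)|t_{W,W}|^2$. The last term is $o(1)|\kappa|$, and
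$\kappa\sim|t_{W,W}|^2/|\chi|^2$. So the sign is $+$ and $n\sim d(W)$. \hfill$\Box$

\medskip
The category $\cS$ is not unitary. The next lemma is our substitute for unitarity.

\begin{lem}\label{bend}
Let $W$ be a gluon, and consider morphisms between powers of $W$. \\
{\rm (1)} The results of bending an outer strand of a morphism $a$ in $\cS$ and in $\cB$
differ by $o(1)\|a\|_2$ in the norm $\|\cdot\|_2$. \\
{\rm (2)} Every summand $Z$ of $W^k$ satisfies $\dim_\cS Z\sim d(Z)$. \\
{\rm (3)} The composite in $\cB$ of two morphisms $a,b$ along a single strand has Hilbert norm
$\|a\|_2\|b\|_2/\sqrt{d(W)}$. The composite in $\cS$ differs from it by $o(1)$ times
this number.
\end{lem}

\noindent{\it Proof.}
(1) The monodromy $m(W^k,W)$ is a product of $k$ conjugates of $m(W,W)$ by braids on
the first $k$ strands. So $\|(t_{Z,W}\otimes1)(1_Z\otimes v)\|=o(1)/\sqrt{d(W)}$ for
$Z\subset W^k$, by Proposition \ref{gluon}(2). By (\ref{est}), the cup
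$\sqrt n\,\Psi^{-1}(1_Z\otimes v)$ of $\cS$ differs from $\sqrt n\,(1_Z\otimes v)$ by $o(1)$
in operator norm. The same is true for caps.

By naturality, it suffices to consider the bending map $\Hom(ZW,Z')\to\Hom(Z,Z'W)$ for
simple $Z,Z'$. In $\cB$ it multiplies operator norms by $\sqrt{d(Z')/d(Z)}$. If
$d(Z')\ge d(Z)$, the relative error is therefore $o(1)$. If $d(Z')\le d(Z)$, the same
argument applies to the inverse map, and the claim follows by inversion.

(2) Bending preserves the trace pairing in both categories. So (1) gives
$\dim_\cS Z'/d(Z')\sim\dim_\cS Z/d(Z)$ for simple $Z'\subset ZW$, and we use induction on $k$.

(3) Bend $a$ and $b$ to morphisms $\hat a:\one\to W^iW$ and $\hat b:W\to W^j$. The
composite is obtained by bending $(1\otimes\hat b)\hat a$. This vector has the stated
norm because $W$ is simple. Each bending and each associator contributes a relative
error $o(1)$. \hfill$\Box$

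\section{Lie algebras of infinite dimension}
In this section $\g$ is a gluon whose dimension $n$ is not finite. Objects are
summands of powers of $\g$, and $\Tr$ and $\dim$ are taken in $\cS$. By Lemma
\ref{bend}(2), dimensions are positive up to factors $1+o(1)$. We use index notation for
diagrams: indices label strands, and repeated indices are contracted. The bracket
is $f_{abc}$.

\subsection{The spectrum on $\g\otimes\g$}
Put $\psi=x_a\otimes x_a=t/\chi$, which is self-adjoint. Let $Q(Z)$ be the value of
$-x_ax_a$ on a simple object $Z$, so that $Q(\g)=1$. On a simple summand $Z''$ of
$Z\otimes Z'$, $\psi$ acts by $\frac12(Q(Z)+Q(Z')-Q(Z''))$. The Jacobi identity gives
\begin{equation}\label{anti}
 \psi(1-s)=P_\g\quad\text{on }\g\otimes\g,
\end{equation}
where $P_\g=f_{abe}f_{cde}$ is the projection onto a copy of $\g$. Thus
$\Lambda^2\g=\g\oplus\Lambda_0$, with $\psi=\frac12$ on $\g$ and $\psi=0$ on $\Lambda_0$.
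In particular $P_\g$ is an orthogonal projection. From $\Tr_\g(x_ax_b)=-\delta_{ab}$ and
$\Tr_\g(x_ax_bx_c)=-\frac12f_{abc}$, we get
\begin{equation}\label{mom}
 \Tr_{\g\otimes Z}\psi^2=Q(Z)\dim Z,\qquad \Tr_{\g\otimes Z}\psi^3=\tfrac14Q(Z)\dim Z .
\end{equation}
Let $P_+$ be the projection onto $S^2\g$. Let $P_x$ be the spectral projections of $\psi$
on $S^2\g$, with ranges $Y_x$ of dimensions $y_x$. Then
\begin{equation}\label{mom2}
 \sum_xx^2y_x=\tfrac34n,\qquad\sum_xx^3y_x=\tfrac18n .
\end{equation}

\begin{lem}\label{gap}
If $Z\not\cong\one$ is simple, then $Q(Z)\ge\frac14-o(1)$. If moreover
$Z\subset\g\otimes\g$, then $d(Z)\ge d(\g)/17$. Hence $Y_1=\one$, and the other
eigenvalues $x$ are finite and at most $\frac78+o(1)$.
\end{lem}

\noindent{\it Proof.}
The action on $Z$ is non-zero by Proposition \ref{gluon}(3). So $\g\otimes Z$ contains
$Z$, with $\psi=\frac12$. If $Z\subset\g\otimes\g$, it also contains $\g$, with
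$\psi=Q(Z)/2$. Compare each of these terms with the first formula of (\ref{mom}). The
last sentence follows from $Q=2-2x$ on $Y_x$ and (\ref{mom2}). \hfill$\Box$

\medskip
Let $F=F_{ab,cd}$ be a linear combination of the $P_x$. Put $F_1=F_{ab,cd}$,
$F_2=F_{ac,bd}$ and $F_3=F_{ad,bc}$, and regard all three as operators from the strands $cd$
to the strands $ab$. Let $\psi_1,\psi_2,\psi_3$ be the actions of $\psi$ on the pairs $ab$,
$ac$, $ad$ of such tensors. By invariance, $\psi_1+\psi_2+\psi_3=1$. We write $\equiv$ for
equality modulo {\it trees}, by which we mean $f_{abe}f_{cde}$ and its permutations.

Let $\{i,j,k\}=\{1,2,3\}$. Since $\g$ occurs once in $\Lambda^2\g$, (\ref{anti}) gives
$\psi_iF_j\equiv\psi_iF_k$. For $F=P_x$ we also have $\psi_jF_j=xF_j$. Solving these
linear equations, we obtain
\begin{equation}\label{cross}
 \psi_iF_j\equiv\tfrac12(1-x)(F_j+F_k-F_i)\qquad(F=P_x).
\end{equation}
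The operator $F_2$ commutes with $s$, so it preserves $\Lambda_0$. Let $R(F)$ be its
restriction to $\Lambda_0$. Then
\begin{equation}\label{Rvals}
\begin{gathered}
 R(P_1)=\tfrac1n,\qquad R(P_+)=-\tfrac12,\qquad R(\psi P_+)=R(\psi^2P_+)=0,\\
 \Tr\,R(P_x)=-(\tfrac12+x)y_x\quad(x\neq1).
\end{gathered}
\end{equation}
The first two formulas are immediate. Trees vanish on $\Lambda_0$, and $\psi P_+$ is a
combination of trees. Next, $\psi^2P_+\equiv\psi^2$, and the part of
$(x_ex_h)_{ab}(x_ex_h)_{cd}$ which is antisymmetric in $ab$ factors through $\g$. Finally,
for $F=P_x$ with $x\ne1$, the trace of $F_2$ is $-y_x/2$ on $\Lambda^2\g$ and $xy_x$ on $\g$.

\begin{lem}\label{coarse}
Every eigenvalue $x\neq1$ is infinitesimally close to $0$, $\frac12$ or $-\frac12$.
\end{lem}

\noindent{\it Proof.}
Let $\iota:\g\to\g\otimes\g$ be an isometry with $\iota\iota^*=P_\g$. Then
$\psi_2F_1=(\iota^*\otimes1)(1\otimes F)(\iota\otimes1)$, composed in $\cS$. On $\Lambda_0$
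we have $F_1=0$ and $F_3=-F_2$. So (\ref{cross}) gives
\begin{equation}\label{pos}
 -(1-x)R(P_x)=(\iota^*\otimes1)(1\otimes P_x)(\iota\otimes1)|_{\Lambda_0}.
\end{equation}
Suppose that $x$ contradicts the lemma. By Lemma \ref{gap} and (\ref{mom2}), $y_x/n$ is
finite and not infinitesimal. Let $e$ be the orthogonal projection onto the image of
$R(P_x)$. By (\ref{pos}), this image is isomorphic to a summand of $\g\otimes Y_x$ on which
$\psi=\frac12-x$. So (\ref{mom}) gives $\Tr\,e=O(n)$. From $R(\psi^2P_+)=0$ we get
\begin{equation}\label{sumrule}
 -x^2\Tr(eR(P_x))-\sum_{x'\neq x,1}x'^2\,\Tr(eR(P_{x'}))=\frac{\Tr\,e}{n}=O(1).
\end{equation}
By (\ref{pos}), each of the two terms on the left, with its sign, has the form
$\Tr(e(\iota^*\otimes1)(1\otimes G^2)(\iota\otimes1))$. Here $G$ is a sum of operators
$x'(1-x')^{-1/2}P_{x'}$, so $G=G^*$ and $\|G\|_2^2=O(n)$. By Lemma \ref{bend}, this trace
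equals $\|(1\otimes G)(\iota\otimes1)e\|_2^2+o(n)$, with the composite taken in $\cB$. So
both terms are non-negative up to $o(n)$, and therefore both are $o(n)$. But the first is
$x^2(\frac12+x)y_x$ by (\ref{Rvals}). This is a contradiction. \hfill$\Box$

\begin{prop}\label{spectrum}
The operator $\psi$ has exactly four eigenvalues $1,\alpha,\beta,\gamma$ on $S^2\g$. The
numbers $\alpha,\beta$ are non-zero and infinitesimal, and $\gamma\approx\frac12$. The
object $Y=Y_\gamma$ is simple, of dimension $y\sim n$. If $Y\not\cong\g$, then $\g$ and $Y$
each occur exactly once in $\g\otimes Y$.
\end{prop}

\noindent{\it Proof.}
Put $T=\psi P_+$ and $\Gamma F=\frac12(F_2+F_3)$. Then $\Gamma^2=\frac12(\Gamma+1)$, and
$\Gamma T=-\frac12T$ by the Jacobi identity. A combination of trees which is symmetric
in $ab$ is a multiple of $T$. So (\ref{cross}) with $i=1$ reads
\begin{equation}\label{anticomm}
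 \Gamma\psi F+\psi\Gamma F=\Gamma F-\tfrac12(1-\psi)F+\lambda(F)T
\end{equation}
for a linear form $\lambda$. Take $F=T$ and pair with $T$ under the trace form, for which
$\Gamma$ is symmetric. By (\ref{mom2}), this gives $\lambda(T)=\frac34$.

Let $H$ be the span of the $P_x$ with $x\neq0$, and put $h=\dim H$. It has the basis
$T,\psi T,\dots,\psi^{h-1}T$. By (\ref{anticomm}), $\Gamma$ preserves $H$ and is triangular in
this basis, with diagonal $-\frac12,1,-\frac12,1,\dots$. In particular
$P_+=n\Gamma P_1\in H$, so $0$ is not an eigenvalue. Let $g,a,b$ be the traces of $\Gamma$,
$\psi$, $\Gamma\psi$ on $H$. The traces of (\ref{anticomm}) and of its product with $\Gamma$ give
\[
 2b=g-\tfrac h2+\tfrac a2+\tfrac34,\qquad a+\tfrac b2=\tfrac h2-\tfrac38 .
\]
Hence $a=\frac h2-\frac12$ if $h$ is even, and $a=\frac h2-\frac13$ if $h$ is odd.

Let $k,l,j$ be the numbers of eigenvalues near $\frac12$, $0$, $-\frac12$. By Lemma
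\ref{gap} and (\ref{mom2}), the eigenspaces with $x\not\approx0$ have total dimension $O(n)$,
and $k,j$ are finite. In particular $l\geq1$. We have $h=1+k+l+j$ and
$a=1+\frac12(k-j)+o(1)(l+1)$. Comparing the two expressions for $a$, we see that $l$ is finite,
that $h$ is even, and that $l+2j=2$. Thus $l=2$ and $j=0$.

It follows that $\psi\geq-o(1)$ on $\g\otimes\g$, and by additivity on $\g\otimes Z$ for all
$Z\subset\g\otimes\g$. So the negative eigenvalues contribute only $o(\dim Z)$ to the second
formula of (\ref{mom}). Let $Z$ be a simple summand of a $Y_x$ with $x\approx\frac12$. That
formula shows that the part of $\g\otimes Z$ consisting of copies of $\g$ and $Z$, where
$\psi\approx\frac12$, has dimension at most $(2+o(1))d(Z)$. Both $\g$ and $Z$ occur. So either
$Z\cong\g$, or $d(Z)\geq(1-o(1))d(\g)$. By (\ref{mom2}), the $Y_x$ with $x\approx\frac12$ have total
dimension $\sim n$. Hence there is only one such $Z$, and the remaining assertions follow.
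\hfill$\Box$

\subsection{The enveloping matrix algebra}
\begin{prop}\label{algebra}
Put $A=\one\oplus\g$ if $Y\cong\g$, and $A=\one\oplus\g\oplus Y$ otherwise. Then $A$ is a simple
associative algebra in $\cS$, generated by $\g$, and the action of $\g$ on $A$ is given by commutators. In
the second case, $A$ has an anti-involution $\vartheta$ which is $-1$ on $\g$.
\end{prop}

\noindent{\it Proof.}
Apply $R$ to $(\psi-\alpha)(\psi-\beta)P_+$. By (\ref{Rvals}), $R(P_\gamma)$ is a scalar, and its trace
shows that it is $\sim-2/n$. So there is an operator $M=c_1P_1+cP_\gamma$ with $R(M)=0$ and
$\Tr(\psi M)=n/8$, and it has $c_1\approx\frac12$ and $c\approx\frac14$. These two conditions say that
\begin{equation}\label{gauss}
 M_{ac,bd}-M_{ad,bc}=\tfrac14f_{abe}f_{cde}.
\end{equation}

{\it The case $Y\cong\g$.}\
The space $\Hom(\one,\g^3)$ is two-dimensional and contains the alternating tensor $f$. So the
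embedding $\g\to S^2\g$ is given by a totally symmetric tensor. Hence there is a commutative
product $\circ$ on $\one\oplus\g$, with unit $\one$ and an invariant form, such that
$\langle(a\circ b)\circ c,d\rangle=-M_{ab,cd}$. Now (\ref{gauss}) becomes
\[
 (a\circ b)\circ c-a\circ(b\circ c)=-\tfrac14[[a,c],b].
\]
Put $ab=\frac12[a,b]+a\circ b$. In $(ab)c-a(bc)$, the terms with two brackets add up to
$\frac14[[a,c],b]$. The mixed terms cancel, because $\g$ acts by derivations of $\circ$. So the
product is associative.

{\it The case $Y\not\cong\g$.}\
Regard $\one\oplus Y$ as a subobject of $S^2\g$. Define operators $D_a$ on $A$ as follows. On $\g$, put
$D_ab=M^{1/2}(a\otimes b)\in\one\oplus Y$. On $\one\oplus Y$, let $D_a$ be minus the transpose of this
map. Put
\[
 L_a=D_a+\tfrac12x_a,\qquad E_{ab}=[L_a,L_b]-L_{[a,b]}=[D_a,D_b]-\tfrac14x_{[a,b]} .
\]
We will show that $E=0$. It vanishes on $\g$ by (\ref{gauss}), and on $\one$ because $M$ is
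symmetric. Being skew, it preserves $Y$. Thus $E=(E_{ab})\in\End(\g\otimes Y)$. We have $E^\#=-E$,
where $\#$ is the transposition of the $\g$-strand. By Lemma \ref{bend}, $\#$ is isometric up to a factor $1+o(1)$.

On $\g^3$, let $P=1\otimes P_\gamma$ and $\sigma=Ps_{12}P\in\End(\g\otimes Y)$. The matrix of $c\sigma$ is
$(a,e)\mapsto-D_eD_a|_Y$, and $D_eD_e=-c$ on $Y$. The Jacobi identity gives
$D_eE_{ab}+D_aE_{be}+D_bE_{ea}=0$ on $Y$. Applying $D_e$, we get
\begin{equation}\label{bianchi}
 E=\sigma E-(\sigma E)^\# .
\end{equation}
Let $\Pi$ be the projection onto the unique copy of $\g$ in $\g\otimes Y$. The morphism $\sigma^\#$ factors
through $\g$ and has trace $y$, so $\sigma^\#=(y/n)\Pi$. We claim that
\begin{equation}\label{sigma}
 \sigma\Pi\approx\tfrac12\Pi,\qquad {\rm Re}\,\sigma\le o(1)\ \text{ on the range of }1-\Pi .
\end{equation}
The eigenvalue of $\sigma$ on $\Pi$ is $\Tr(\sigma\sigma^\#)/y=\Tr(P_\gamma\,\Gamma P_\gamma)/y$. Permuting the strands
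in (\ref{gauss}) gives $(1-\Gamma)M=\frac14T$. Pairing this with $P_\gamma$, we find that the eigenvalue is
$1-\gamma/4c-c_1/cn\approx\frac12$. The unique copy of $Y$ in $\g\otimes Y$ is the image of the coaction.
The symmetrizer of $\g^3$ kills it, since $f$ is alternating, and so $\sigma=-\frac12$ there.

Consider any other isotypic component $Z$ of $\g\otimes Y$. It is not trivial. Let $w$ be the value of
$\psi_{12}+\psi_{13}$ on it. Then $Q(Z)\approx2-2w$, so $-o(1)\le w\le\frac78+o(1)$. If $w\approx0$, we use
$P\psi_{13}P=w/2$ and $\psi\geq\gamma P_\gamma-o(1)$. They show that $(P_\gamma)_{13}$ has infinitesimal norm on
$Z$, and hence so has $\sigma=s_{12}(P_\gamma)_{13}P$. If $w\not\approx0$, then $Z$ has no summand in common with
$\g\otimes\g$, by Proposition \ref{spectrum}. So $\psi_{12}(1-s_{12})$ vanishes on $Z$, by (\ref{anti}). Since
$\psi_{13}s_{12}P=\gamma s_{12}P$, compression by $P$ gives
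\[
 (w-\gamma)\sigma=w/2 .
\]
If $w>\gamma$, then $\sigma\geq\frac76-o(1)$, contrary to $\|\sigma\|\le1+o(1)$. So $w<\gamma$ and $\sigma<0$. This proves
(\ref{sigma}).

Take the Hilbert inner product of (\ref{bianchi}) with $E$. We obtain
\[
 \|E\|_2^2=2\,{\rm Re}\langle E,\sigma E\rangle+o(1)\|E\|_2^2\le\|\Pi E\|_2^2+o(1)\|E\|_2^2 .
\]
Suppose that $E\neq0$. Then $E$ is a multiple of $\Pi$ up to a relative error $o(1)$. From $E^\#=-E$ and
$\Pi^\#=(n/y)\sigma$, we get $\|\sigma+\Pi\|_2=o(1)\|\Pi\|_2$. This contradicts $\sigma\Pi\approx\frac12\Pi$.

So $L$ is a representation of $\g$, and it commutes with $L'_a=L_a-x_a$. The summand $\one$ generates $A$
under either of $L$ and $L'$. Therefore a polynomial in the $L_a$ is determined by its value on $\one$, and $A$
is identified with the algebra of these polynomials. Under this identification $L'$ is the right
multiplication. The operator $\vartheta=1\oplus(-1)\oplus1$ conjugates $L_a$ to $-L'_a$, so it is an anti-involution.

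In both cases the summands of $A$ are simple and pairwise non-isomorphic. Multiplication by $\g$ has non-zero
components from $Y$ to $\g$ and from $\g$ to $\one$. Hence $A$ is simple. \hfill$\Box$

\section{Weakly coupled systems and quantum groups at roots of unity}
\subsection{Tensor powers of bounded length}
In the next statement, the ultraproducts are restricted to objects which do not depend on $p$.

\begin{prop}\label{local}
Let $W$ be a gluon. There is $q=e^{\pi i\tau}$, with $\tau\neq0$ real and infinitesimal, for which the following holds. \\
{\rm (1)} If $d(W)$ is finite, then for some simple Lie algebra there is a fully faithful braided functor from
the ultraproduct of the $\cT_{q_p}$ to $\cB$, sending the adjoint module to $W$. \\
{\rm (2)} If $d(W)$ is infinite, there is such a functor from an ultraproduct of categories $\cH(q_p,N_p)$, sending
$\bar VV$ to the object $A$ of Proposition \ref{algebra}. Here $N$ is real and infinite, and $\tau N\approx0$.
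\end{prop}

\noindent{\it Proof.}
(1) The subcategory of $\cS$ generated by $W$ is semisimple, rigid and of moderate growth over the algebraically
closed field $K$, and no object has a negative dimension. By Deligne's theorem \cite{De1}, it is ${\rm Rep}\,G$ for a reductive
group $G\subset{\rm Aut}(W)$. The Killing form of $W$ is non-degenerate. By Proposition \ref{gluon}(3), $G$ fixes every
tensor fixed by the inner automorphisms of $W$. So $G$ consists of inner automorphisms. The action of $W$ commutes
with all morphisms, so $G$ contains all of them. As $W$ is irreducible, it is a simple Lie algebra.

By Proposition \ref{gluon}(2), $t=\hbar\Omega$, where $\Omega$ is the Casimir tensor and $\hbar=2\pi i\tau$. By Proposition
\ref{deq}, the corresponding subcategory of $\cB$ is the quantization of $({\rm Rep}\,G,\hbar\Omega)$. For formal $\hbar$, this
quantization is equivalent to the category of modules over the quantum group \cite{Dr}. On any finite set of objects, such an
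equivalence is a solution of finitely many equations which are analytic in $\hbar$. By Artin's theorem \cite{Ar}, there is a
convergent solution with the same constant term. We evaluate it at $\hbar_p$, and let the finite set grow slowly with $p$.

(2) The projection $A\to\one$ is a trace, because it is invariant under $W$. It is non-degenerate because $A$ is
simple. Let $\tr$ be a multiple of it, with dual bases $e_i,e^i$. The center of $A$ is $\one$, and $\tr(e_ie^i)=\dim A\neq0$. So we can scale
$\tr$ in such a way that
\begin{equation}\label{fierz}
 \tr(ae_i)\tr(e^ib)=\tr(ab),\qquad e_iae^i=\tr(a),\qquad e_ia\,\vartheta(e^i)=\vartheta(a),
\end{equation}
the last rule being present only if $\vartheta$ is. To check that rule, note that $z=e_i\vartheta(e^i)$ is a scalar, that
$e_ia\,\vartheta(e^i)=z\vartheta(a)$, and that $z^2=e_ie_je^i\vartheta(e^j)=1$. We choose the sign of $\tr$ so that $z=1$. Put $N=\tr(1)$. Then
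$N^2=\dim A$.

Consider the Brauer category with loop value $N$, oriented if there is no $\vartheta$. A diagram from $(\bar VV)^k$ to
$\one$ arranges the $k$ pairs of strands in cycles. Assign to it the product, over the cycles, of the traces of the
products of the arguments, applying $\vartheta$ to each argument traversed backwards. The rules (\ref{fierz}) are exactly the
rules for composing diagrams. So we get a symmetric functor with $\bar VV\mapsto A$. Since $W$ acts by commutators,
$t$ is the image of $\hbar\Omega$ for some $\hbar\in K$. Here $\Omega$ is the usual infinitesimal braiding, which on $V\otimes V$ is the flip,
minus the cup-cap in the unoriented case.

As $N$ is not an ordinary integer, the Brauer category is semisimple \cite{De2}. The Casimir operator of a simple object with
$j$ boxes is $jN$ plus an ordinary integer. It follows that no non-trivial simple object has an image containing $\one$, so the
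functor is fully faithful. It also follows that $\chi\sim-2N\hbar$, and that the eigenvalue $\alpha\chi\neq0$ of $t$ is a rational multiple of $\hbar$.
Hence $\hbar=2\pi i\tau$ is imaginary, $N$ is real, and $\tau N\approx0$.

A product of $k$ operators $\hbar\Omega_{ij}$ is a combination of diagrams whose coefficients have absolute sum at most
$(C|\hbar N|)^k$, with $C$ finite. So the series defining the quantization of the Brauer category converge. By Le and Murakami \cite{LM}, this
quantization satisfies the HOMFLY or Kauffman relations. It therefore receives a functor from the skein category. The skein category over $K$
is semisimple, since $q^j\neq1$ and $q^{N}\ne\pm q^{j'}$ for ordinary integers $j\neq0$ and $j'$ \cite{We2, Bru}. So the functor is faithful, and it is full by a count of
dimensions. Proposition \ref{deq} completes the proof. \hfill$\Box$

\subsection{Tensor powers of arbitrary length}
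For a given $p$, Proposition \ref{local} describes only an initial part of the category generated by $W_p$. We now show
that this part determines the rest, starting with a fixed simple Lie algebra $\g$.

Choose $e\geq1$ such that $e\varpi_i$ is in the root lattice for each fundamental weight $\varpi_i$. We call the $e\varpi_i$
{\it letters}. A {\it head} is a dominant weight in the root lattice with all coordinates smaller than $e$. A {\it word}
$a=(\nu;x_1,\dots,x_k)$ is a head followed by letters. Put $V_a=V_\nu\otimes V_{x_1}\otimes\cdots\otimes V_{x_k}$, which is tilting for $q$
near $1$. The weight of $a$ is $\lambda=\nu+\sum x_i$, and its {\it height} is $|a|=\langle\lambda,\rho^\vee\rangle$. Each dominant
$\lambda$ in the root lattice is the weight of a word $[\lambda]$, unique up to the order of the letters.

Given $L$, a {\it move} is either a crossing of two adjacent letters, or a {\it coupon} $g\otimes1$, where
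$g:V_a\to V_b$ with $|a|,|b|\le L$ and $|a|\neq|b|$. A {\it diagram} is a composable sequence of moves.

\begin{lem}\label{ladder}
There is an $L$ such that the following holds for all $q$ near $1$ and all words $a,b$. The space $\Hom(V_a,V_b)$ has a basis of
diagrams whose height first decreases and then increases, in the weak sense. If $a,b$ have the same weight, all
basis elements but one pass through a smaller height.
\end{lem}

\noindent{\it Proof.}
For $q=1$, the multiplicity of $V_\mu$ in $V_\lambda\otimes V_x$ is the dimension of the space of vectors of weight
$\mu-\lambda$ in $V_x$ killed by all $E_i^{\lambda_i+1}$ \cite{PRV}. Choose $M$ with $E_i^M=0$ on $V_x$ for all letters $x$. Let
$\lambda^\flat$ be obtained from $\lambda$ by subtracting letters $e\varpi_i$ as long as the $i$-th coordinate stays at least $M$, and put
$\mu^\flat=\mu-\lambda+\lambda^\flat$. The multiplicity is unchanged when $\lambda,\mu$ are replaced by $\lambda^\flat,\mu^\flat$.

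There are finitely many $\lambda^\flat$. So, for $q$ near $1$, the modules $V_{[\lambda^\flat]}\otimes V_x$ are semisimple with the classical
multiplicities. Take a basis of $\Hom(V_{\mu^\flat},V_{\lambda^\flat}\otimes V_x)$. The images of the highest vector have linearly independent
components along (highest vector)$\,\otimes V_x$, because $V_{\lambda^\flat}$ is irreducible. Extend these maps by zero to $V_{[\mu^\flat]}$, tensor them with the
identity on the subtracted letters, and reorder the letters by crossings. We get diagrams
$V_{[\mu]}\to V_{[\lambda]}\otimes V_x$ of non-decreasing height, if $L$ is large. For $\mu=\lambda+x$ we use crossings only. Their leading components
are still independent, since the $R$-matrix is triangular.

Let $m_\lambda(b)$ be the classical multiplicity of $V_\lambda$ in $V_b$. Composing the above diagrams along the letters of $b$, we get
$m_\lambda(b)$ diagrams $U^\lambda_i:V_{[\lambda]}\to V_b$. Their values on the highest vector are independent. This follows by induction on the length of $b$,
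by looking at a maximal weight in the product of all factors but the last. Dually, we get $m_\lambda(a)$ diagrams
$D^\lambda_j:V_a\to V_{[\lambda]}$ whose highest coordinates are independent linear forms. The products $U_i^\lambda D_j^\lambda$ are independent: in a linear
relation, take $\lambda$ maximal and restrict to the weight space of $\lambda$. Their number is $\sum_\lambda m_\lambda(a)m_\lambda(b)=\dim\Hom(V_a,V_b)$.
\hfill$\Box$

\medskip
The $V_x$ generate the representations of the adjoint group. We enlarge $L$ so that it exceeds the height of every word with three
letters, and so that the adjoint module and all $V_\nu$ are summands of modules $V_a$ with head $0$ and $|a|\le L$.

\begin{lem}\label{extend}
Let $q$ be near $1$. Let $Y_\nu,Y_x$ be objects of a unitary braided fusion category $\cK$, with $Y_0=\one$. Suppose that for
$|a|,|b|\le2L$ we are given linear bijections $\Hom(V_a,V_b)\to\Hom(Y_a,Y_b)$ which respect composition, crossings of letters, and
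tensoring on the right with a letter. Then their restrictions to words with head $0$ extend to a braided tensor functor $\cT_q\to\cK$ which
kills all negligible morphisms.
\end{lem}

\noindent{\it Proof.}
Each diagram has a value in $\cT_q$ and a value in $\cK$. We first show that the two values agree for diagrams from $\one$ to $\one$. We will use only
the naturality of the braiding and identities in height at most $2L$, both of which hold in either category.

Let us allow a coupon to act on the head and a block of adjacent letters in any position. This means that the block is carried to the left over the other
letters, and that the output is carried back over them. A {\it peak} of height $h$ is a composite $D\beta U$, where $U$ is such a coupon going up to
height $h$, $\beta$ is a sequence of crossings, and $D$ is such a coupon going down. We claim that a peak is a linear combination of diagrams
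which stay below height $h$.

We use induction on the number of crossings of $\beta$. Apply Lemma \ref{ladder} to the words $(\nu;x,x')$ and $(\nu;x',x)$. It shows that a crossing is a
multiple of the opposite crossing plus a sum of terms $U'D'$, where $D'$ and $U'$ are coupons placed at the position of that crossing.
Each such term cuts the peak into two peaks with fewer crossings. So we may change crossings of $\beta$ at will.

Mark the head and the strands which meet $U$ or $D$. Arrange that marked strands always pass over unmarked ones. By naturality, the peak then equals
$\beta_2(\Gamma\otimes\beta_0)\beta_1$. Here the $\beta_i$ are braids of letters, and $\Gamma$ is a peak on the marked strands, of some height $h_0\le2L$. By Lemma
\ref{ladder}, $\Gamma$ is a combination of diagrams which stay below $h_0$. This proves the claim. Applying it repeatedly reduces any diagram from $\one$ to $\one$ to a
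scalar, which is the same in both categories.

Now consider words with head $0$. Linear combinations of diagrams between them can be tensored on the right with a letter, and also on the left,
by conjugating with a braid. The cups and caps of letters are coupons, and they satisfy the conjugate equations in both categories.
Let $f$ be a combination of diagrams whose value in $\cT_q$ is negligible. By bending, we may assume that its source is $\one$. Then $gf=0$ in $\cT_q$ for every
diagram $g$ back to $\one$, and so $gf=0$ in $\cK$. Since the given maps are bijective, the span of the values of diagrams in $\cK$ is closed under
adjoints. Taking $g=f^*$, we get $f=0$ in $\cK$.

By Lemma \ref{ladder}, the diagrams span the Hom spaces of $\cT_q$. We thus have a well-defined braided functor on the words with head $0$, and it kills negligible
morphisms. Every object of $\cT_q$ is a summand of a sum of such words. \hfill$\Box$

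\begin{prop}\label{global}
Let $W$ be a gluon. For almost all $p$, there is a braided fusion category which has dominant braided functors both to the category generated by $W_p$ and to
some $\cC(\g,k)_0$.
\end{prop}

\noindent{\it Proof.}
For almost all $p$, Proposition \ref{local} gives a braided functor from $\cT_q$ or $\cH(q,N)$ to $\cC_p$ which kills negligible morphisms. (We drop the index $p$ from
$q$, $\tau$ and $N$.) For $\cT_q$ this is Lemma \ref{extend}. For $\cH(q,N)$, (H1) extends the given maps on $\End(A^k)$, $k\le3$, to homomorphisms on all
$\End(A^k)$, compatible with tensoring by $A$ on both sides. These extend to all Hom spaces because $\one$ is a summand of $A$. The image is closed under
adjoints, because the map on $\End(A^2)$ is onto. So negligible morphisms are killed, as above.

The functor preserves traces. Indeed, its source is generated by simple objects of positive dimension with simple images. On a simple object,
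two solutions of the conjugate equations with positive and equal left and right loop values define the same partial traces. Hence all idempotents in the
source have non-negative traces. It remains to determine $\tau$ and $N$. By reversing the braiding, we may assume $\tau>0$.

In the case of $\cT_q$, the twist of $W_p$ is a root of unity by Vafa's theorem, so $\tau=a/\ell$ is rational. Consider the open set of strictly dominant real weights $u$ with
$1<(u,\theta)<2$ and $(u,\alpha)<1$ for all other positive roots $\alpha$. It is not empty. Since $\tau$ is small, it contains a point $\tau(\lambda+\rho)$ with $\lambda$
dominant and in the root lattice. Then $\dim V_\lambda<0$, so $\lambda$ is outside the alcove (\ref{alcove}). This forces $a=1$ and $r\mid\ell$. So the functor factors
through $\cC(\g,k)_0$.

In the case of $\cH(q,N)$, an idempotent $\pi\in\End(V^j)$ gives the idempotent $1\otimes\pi$ on $\bar V^jV^j\cong A^j$. So $(\dim V)^j\,\Tr\,\pi\geq0$. Each sequence in (H2), multiplied by
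$(\dim V)^j$, must therefore reach $0$ before it can become negative. In the HOMFLY case we may assume $N>0$, by the choice of the sign of $\tr$. If $N>0$, the antisymmetrizers
change sign at $j=\lfloor N\rfloor+2$ unless $N\in\mathbb Z$. Then the symmetrizers change sign when the factor $[\lfloor1/\tau\rfloor+1]$ appears, unless $1/\tau\in\mathbb Z$. In the Kauffman case
with $N<0$, the last factors in (H2) are proportional to $\cos\pi\tau(j-N/2)$ and $\sin\pi\tau(j-1+N/2)$. They give $1/\tau\in2\mathbb Z$ and $N\in2\mathbb Z$ in the same way. Now
(H3) applies. \hfill$\Box$

\subsection{The main theorem}
\begin{thm}\label{main}
There is an absolute constant $\delta>0$ with the following property. Let $\Delta$ be a unitary braided fusion category with even $\Delta^d$, generated by a $\delta$-weakly coupled
object. Put $\cC=\Delta\rtimes\Delta^d$. Then there are simple Lie algebras $\g_1,\dots,\g_s$ $(s\geq0)$ and non-zero integers $k_1,\dots,k_s$ such that
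\[
 \cC_{ad}^\natural\ \simeq\ \cL:=\bigl(\cC(\g_1,k_1)_0\boxtimes\cdots\boxtimes\cC(\g_s,k_s)_0\bigr)^\natural .
\]
The maximal Tannakian subcategory $\cE$ of $\cC_{ad}^d$ is pointed, and
\[
 (\cC\cap\cE')\rtimes\cE\ \simeq\ \cP\boxtimes\hat\cL,
\]
where $\cP$ is a pointed modular category and $\hat\cL$ is a minimal non-degenerate extension of $\cL$.
\end{thm}

\noindent{\it Proof.}
The second assertion follows from the first and Lemma \ref{prelim}(2). The image of the generator in $\cC$ is a $\delta$-weakly coupled generator. So, if no $\delta$ works, there is
a sequence $(\cC_p,X_p)$ as in Subsection \ref{ultra} in which every $\cC_p$ violates the first assertion.

Let $\cal W$ be the termwise finite set of gluons which occur in some $\xi_{Z,U}$, where $Z\subset X^2$ and $U\subset X$ are simple. Let $\cal Q$ be the subcategory generated termwise by $\cal W$.
Then ${\cal Q}\subset\cC_{ad}$. We claim that equality holds.

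Let $Y$ be any simple object of ${\cal Q}'$ and let $U\subset X$ be simple. Let $Z$ be a common simple summand of $\bar YY$ and $U\bar U$. Then $Z\subset X^2$, and $Z$ centralizes
$\cal W$. By Proposition \ref{gluon}(1), no gluon occurs in $\xi_{Z,U'}$ for any simple $U'\subset X$. By Lemma \ref{xi}, each $m(Z,U')$ is a scalar, so $Z$ is invertible by Lemma
\ref{prelim}(3). Hence $ZU\cong U$, and multiplication by $m(Z,U')$ fixes the trace of $m(U,U')$. This trace is not zero, as $m(U,U')\approx1$. So $m(Z,U')=1$ for all $U'$, and $Z=\one$.

It follows that $YU$ is simple for every simple $U\subset X$. By Lemma \ref{prelim}(3) again, $Y$ is invertible. Thus ${\cal Q}'\subset\cC_{pt}$, and ${\cal Q}\supset\cC_{ad}$ as claimed.

For almost all $p$, the conclusion of Proposition \ref{global} holds for all members of ${\cal W}_p$ at once. Otherwise we could pick a failing member for almost every $p$, and these would form a gluon. The
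members of ${\cal W}_p$ centralize each other, by Proposition \ref{gluon}(1). So the product of the categories given by Proposition \ref{global} has dominant braided functors to $(\cC_p)_{ad}$
and to a product of categories $\cC(\g_j,k_j)_0$. By Lemma \ref{prelim}(1), almost all $\cC_p$ satisfy the first assertion. This is a contradiction. \hfill$\Box$

\begin{rem}
{\rm The adjoint object $X$ of $\cC(\g,k)$ satisfies $\|m(X,X)-1\|\le4\pi h^\vee/(k+h^\vee)$. So the hypothesis holds for the category it generates whenever $k\geq4\pi h^\vee/\delta$, and all Lie types and ranks
occur in Theorem \ref{main}.}
\end{rem}

\section{Application to the classification of modular categories}
We keep the constant $\delta$ of Theorem \ref{main}. Our first application answers the question of \cite{DMNO} on the generators of the unitary Witt group for weakly coupled categories.

\begin{thm}\label{witt}
Let $\cC$ be a unitary modular category generated by a $\delta$-weakly coupled object. Then $\cC$ is Witt equivalent to a product of a pointed modular category and categories $\cC(\g,k)$.
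\end{thm}

\noindent{\it Proof.}
Passing from $\cC$ to $(\cC\cap\cE')\rtimes\cE$ preserves the Witt class \cite{DMNO}. So, modulo pointed classes, $\cC$ is Witt equivalent to $\hat\cL$. By Lemma \ref{prelim}(2), the product of the
$\cC(\g_j,k_j)$ is likewise equivalent to a second minimal non-degenerate extension $\hat\cL_1$ of $\cL$. The Longo-Rehren algebra $\bigoplus_{Y}Y\boxtimes\bar Y$, where $Y$ runs over the simple objects of $\cL$, is a
connected \'etale algebra in $\hat\cL\boxtimes\hat\cL_1^{\rm rev}$. Its local modules form a modular category of dimension $(\dim\cL^d)^2\in\{1,4\}$. Such a category is pointed or of Ising type, and
the Ising classes are powers of the class of $\cC(\mathfrak{sl}_2,2)$ \cite{DNO}. \hfill$\Box$

\medskip
A modular category is {\it simple} if it has no proper non-trivial fusion subcategory. For such a category we need no assumption on a generator.

\begin{thm}\label{simple}
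Let $\cC$ be a simple unitary modular category which is not pointed. Suppose that there are non-trivial simple objects $Y,Z$ such that the twists of the simple summands of $Y\otimes Z$ lie in
an arc of length $\delta/8$, and the same holds for $Y\otimes\bar Z$. Then $\cC\simeq\cC(\g,k)_0^\natural$ for a simple Lie algebra $\g$ and an integer $k\neq0$.
\end{thm}

\noindent{\it Proof.}
The only invertible object of $\cC$ is $\one$, and $Z\oplus\bar Z$ is a generator. If $\one$ were the only common summand of $Y\bar Y$ and $Z\bar Z$, then $YZ$ and $Y\bar Z$ would be simple, and $Y$ would be
invertible by Lemma \ref{prelim}(3). So there is a non-trivial common simple summand $W$.

Each of the four monodromies between $Y,\bar Y$ and $Z,\bar Z$ is within $\delta/16$ of a phase. So $m(Y\bar Y,Z\bar Z)$ is within $\delta/4$ of a phase. It has the eigenvalue $1$, so it is within $\delta/2$ of $1$.
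Hence $W\oplus\bar W$ is a $\delta$-weakly coupled generator. Since $\cC=\cC_{ad}=\cC_{ad}^\natural$, Theorem \ref{main} gives $\cC\simeq\cL$. Some factor $\cC(\g_j,k_j)_0$ has a non-trivial image in $\cC$. By simplicity
the functor from this factor is dominant, and Lemma \ref{prelim}(1) applies. \hfill$\Box$

\begin{rem}
{\rm Theorem \ref{simple} applies to the quantum double of any finite system of endomorphisms, braided or not. Thus the simple quantum doubles of subfactors which are not of WZW type
are strongly coupled, with a bound independent of the Jones index and of the depth.}
\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{AP} H. H. Andersen and J. Paradowski, Fusion categories arising from semisimple Lie algebras, Comm. Math. Phys. {\bf 169} (1995).
\bibitem{AST} H. H. Andersen, C. Stroppel and D. Tubbenhauer, Cellular structures using $U_q$-tilting modules, Pacific J. Math. {\bf 292} (2018).
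\bibitem{Ar} M. Artin, On the solutions of analytic equations, Invent. Math. {\bf 5} (1968).
\bibitem{BB} A. Beliakova and C. Blanchet, Skein construction of idempotents in Birman-Murakami-Wenzl algebras, Math. Ann. {\bf 321} (2001).
\bibitem{Atlas} J. Berean-Dutcher, C. Cordova, J. Parra-Martinez and R. Tuddenham, The Anyon Atlas, arXiv:2610.25439.
\bibitem{BER} E. Bodish, B. Elias and D. E. V. Rose, Type $B$ webs, arXiv:2607.13252.
\bibitem{Br} A. Brugui\`eres, Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3, Math. Ann. {\bf 316} (2000).
\bibitem{Bru} J. Brundan, Representations of the oriented skein category, arXiv:1712.08953.
\bibitem{CGY} T. Creutzig, T. Gannon and J. Yang, Classification and VOA reconstruction of braided fusion categories of type $\mathfrak{sl}_N$, arXiv:2611.41450.
\bibitem{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, The Witt group of non-degenerate braided fusion categories, J. Reine Angew. Math. {\bf 677} (2013).
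\bibitem{DNO} A. Davydov, D. Nikshych and V. Ostrik, On the structure of the Witt group of braided fusion categories, Selecta Math. {\bf 19} (2013).
\bibitem{De1} P. Deligne, Cat\'egories tensorielles, Mosc. Math. J. {\bf 2} (2002).
\bibitem{De2} P. Deligne, La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel, in: Algebraic groups and homogeneous spaces, Tata Inst. (2007).
\bibitem{DR} S. Doplicher and J. E. Roberts, A new duality theory for compact groups, Invent. Math. {\bf 98} (1989).
\bibitem{Dr} V. G. Drinfeld, Quasi-Hopf algebras, Leningrad Math. J. {\bf 1} (1990); On quasitriangular quasi-Hopf algebras and a group closely connected with ${\rm Gal}(\bar{\mathbb Q}/\mathbb Q)$, ibid. {\bf 2} (1991).
\bibitem{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, On braided fusion categories I, Selecta Math. {\bf 16} (2010).
\bibitem{EM} C. Edie-Michell, Classifying fusion categories $\otimes$-generated by an object of small Frobenius-Perron dimension, arXiv:1810.05717.
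\bibitem{El} B. Elias, Light ladders and clasp conjectures, arXiv:1510.06840.
\bibitem{EK} P. Etingof and D. Kazhdan, Quantization of Lie bialgebras II, Selecta Math. {\bf 4} (1998).
\bibitem{FK} J. Fr\"ohlich and T. Kerler, Quantum groups, quantum categories and quantum field theory, Lecture Notes in Math. {\bf 1542} (1993).
\bibitem{Hain} R. Hain, On a generalization of Hilbert's 21st problem, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986).
\bibitem{HRW} S.-M. Hong, E. Rowell and Z. Wang, On exotic modular tensor categories, Commun. Contemp. Math. {\bf 10} (2008).
\bibitem{KW} D. Kazhdan and H. Wenzl, Reconstructing monoidal categories, Adv. Soviet Math. {\bf 16} (1993).
\bibitem{Ko} T. Kohno, Linear representations of braid groups and classical Yang-Baxter equations, Contemp. Math. {\bf 78} (1988).
\bibitem{LM} T. Q. T. Le and J. Murakami, Kontsevich's integral for the Homfly polynomial and relations between values of multiple zeta functions, Topology Appl. {\bf 62} (1995); Kontsevich's integral for the Kauffman polynomial, Nagoya Math. J. {\bf 142} (1996).
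\bibitem{MS} G. Moore and N. Seiberg, Taming the conformal zoo, Phys. Lett. B {\bf 220} (1989).
\bibitem{Mo} H. R. Morton, A basis for the Birman-Wenzl algebra, arXiv:1012.3116.
\bibitem{Mu1} M. M\"uger, Galois theory for braided tensor categories and the modular closure, Adv. Math. {\bf 150} (2000).
\bibitem{Mu2} M. M\"uger, On the structure of modular categories, Proc. London Math. Soc. {\bf 87} (2003).
\bibitem{PRV} K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan, Representations of complex semi-simple Lie groups and Lie algebras, Ann. of Math. {\bf 85} (1967).
\bibitem{Sato} N. Sato, Orbifold aspects of the Longo-Rehren subfactors, arXiv preprint (2004).
\bibitem{Saw} S. Sawin, Quantum groups at roots of unity and modularity, J. Knot Theory Ramifications {\bf 15} (2006).
\bibitem{TuW} I. Tuba and H. Wenzl, On braided tensor categories of type $BCD$, J. Reine Angew. Math. {\bf 581} (2005).
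\bibitem{TW} V. Turaev and H. Wenzl, Semisimple and modular categories from link invariants, Math. Ann. {\bf 309} (1997).
\bibitem{Vo} P. Vogel, Algebraic structures on modules of diagrams, J. Pure Appl. Algebra {\bf 215} (2011).
\bibitem{We1} H. Wenzl, Hecke algebras of type $A_n$ and subfactors, Invent. Math. {\bf 92} (1988).
\bibitem{We2} H. Wenzl, Quantum groups and subfactors of type $B$, $C$, and $D$, Comm. Math. Phys. {\bf 133} (1990).
\end{thebibliography}

\end{document}
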